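# On a Chowla–Selberg formula without complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a zeta function to an integral point of an orthogonal Shimura variety, by summing over all primes the Epstein zeta functions of the lattices of new special endomorphisms of its reductions. We prove that it has a double pole, and that the Faltings height of the point can be read off from the second Laurent coefficient. For elliptic curves with complex multiplication this is the Chowla–Selberg formula, but no complex multiplication is needed.

We also prove a formula of Hardy–Littlewood type, with a power saving, for the intersection of the point with an individual special divisor.

**Contents**

1. Introduction
2. Special divisors and the product formula
3. The arithmetic theta function of a point
4. The limit formula
5. Individual special divisors

## 1. Introduction

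The purpose of this paper is to express the Faltings height of an elliptic curve, or more generally of a point on an orthogonal Shimura variety, in terms of its reductions modulo primes. In the presence of complex multiplication, the height is a logarithmic derivative of an Euler product, by the Chowla–Selberg formula and its generalizations [Co, AGHM2, YZ]. We show that a formula of this kind survives without complex multiplication, with a sum of Epstein zeta functions in place of the logarithmic derivative.

We begin by restricting Kudla's arithmetic theta function to a point. By work of Howard–Madapusi Pera [HM] and Ehlen–Sankaran [ES], this gives a non-holomorphic modular form whose constant term records the height. Its other coefficients mix finite intersection numbers with values of Green functions. The main work is to remove the Green functions, with an error small enough to leave the height visible. Finally, we apply the circle method to isolate a single coefficient.

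To state the results, let $K$ be a number field. For a prime $\mathfrak p$ of $K$, let $\breve O_{\mathfrak p}$ be the completed strict henselization of $O_K$ at $\mathfrak p$, and put
$$\sum_{\mathfrak p,j}{}^{*}\,a_{\mathfrak p,j}:=\frac1{[K:\mathbb Q]}\sum_{\mathfrak p}\log \mathrm{Nm}(\mathfrak p)\sum_{j\ge1}a_{\mathfrak p,j}.$$
We normalize the Faltings height $h$ by the metric $\|\eta\|^2=(2\pi)^{-g}|\int\eta\wedge\bar\eta|$. We write $\gamma$ for Euler's constant and $\psi=\Gamma'/\Gamma$.

**Theorem 1.1.** *Let $E$ and $E'$ be elliptic curves over $O_K$, and let $E_{\mathfrak p,j}$, $E'_{\mathfrak p,j}$ be their base changes to $\breve O_{\mathfrak p}/\mathfrak p^j$.*

*(i) If $E$ has no complex multiplication over $\overline K$, then*
$$\sum_{\mathfrak p,j}{}^{*}\#\{\phi\in \mathrm{End}(E_{\mathfrak p,j})/\mathbb Z:\ 0<|\mathrm{disc}\,\phi|\le X\}
=\frac{2\pi}3X^{3/2}\Big(\log(2\pi\sqrt X)+2h(E)+\gamma-\frac43\Big)+O(X^{1+\epsilon}).$$

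*(ii) If $E$ and $E'$ are not isogenous over $\overline K$, then*
$$\sum_{\mathfrak p,j}{}^{*}\#\{\text{isogenies }E_{\mathfrak p,j}\to E'_{\mathfrak p,j}\text{ of degree}\le X\}
=2\pi^2X^2\Big(\log(2\pi\sqrt X)+h(E)+h(E')+\gamma-\frac34\Big)+O(X^{3/2+\epsilon}).$$

This is a special case of a theorem in arbitrary dimension. Let $L$ be an even unimodular lattice of signature $(N,2)$, let $\mathcal M$ be the integral model of its GSpin Shimura variety, and let $P\in\mathcal M(O_K)$. Its height is $h(P)=2h(A_P)/\dim A_P$, where $A_P$ is the Kuga–Satake variety.

Let $\Lambda$ be the lattice of special endomorphisms of $A_P$ over $\overline K$; we may assume they are defined over $K$. Its orthogonal complement is the transcendental lattice $T$, of signature $(n,2)$ and discriminant $D=|T^\vee/T|$. There is no restriction on $T$, since every even lattice of signature $(n,2)$ embeds primitively in some such $L$ [Ni].

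Let $V_{\mathfrak p,j}\supset\Lambda$ be the lattice of special endomorphisms over $\breve O_{\mathfrak p}/\mathfrak p^j$. Orthogonal projection to $\Lambda^\perp$ induces a quadratic form $Q\ge0$ on $V_{\mathfrak p,j}/\Lambda$. For a K3 surface, these quotients correspond to the line bundles acquired on reduction, cf. [MP]. Define
$$\zeta_P(s)=\sum_{\mathfrak p,j}{}^{*}\sum_{\substack{y\in V_{\mathfrak p,j}/\Lambda\\ Q(y)>0}}Q(y)^{-s},\qquad
\mathcal N_P(X)=\sum_{\mathfrak p,j}{}^{*}\#\{y\in V_{\mathfrak p,j}/\Lambda:\ 0<Q(y)\le X\},$$
and set
$$\kappa=\frac n2+1,\qquad \alpha=\max\Big(\kappa-1,\frac\kappa2\Big).$$

**Theorem 1.2.** *The series $\zeta_P(s)$ converges for $\mathrm{Re}\,s>\kappa$ and continues meromorphically to $\mathrm{Re}\,s>\alpha$. Its only pole there is at $s=\kappa$, where*
$$\zeta_P(s)=\frac{(2\pi)^\kappa\sqrt D}{\Gamma(\kappa)}\left(\frac1{2(s-\kappa)^2}+\frac{h(P)+\log2\pi+\frac12(\gamma-\psi(\kappa))}{s-\kappa}\right)+O(1).$$
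*Moreover,*
$$\mathcal N_P(X)=\frac{(2\pi X)^\kappa\sqrt D}{\Gamma(\kappa+1)}\Big(\log(2\pi\sqrt X)+h(P)+\frac{\gamma-\psi(\kappa+1)}2\Big)+O(X^{\kappa-\frac12+\epsilon}).$$

For a single norm $m$, we work in the setting of Shankar–Shankar–Tang–Tayou [SSTT]. Thus $L$ is now a maximal lattice of signature $(n,2)$ and discriminant $D$, and $\Lambda=0$. Let $I(m,\mu)$ be the finite intersection number of $P$ with the special divisor $\mathcal Z(m,\mu)$, divided by $[K:\mathbb Q]$. Let $\mathsf{Gr}(m,\mu)\ge0$ be Kudla's Green function with parameter $1$, averaged over the conjugates of $P$. With $e(t)=e^{2\pi it}$, the terms of the classical singular series are
$$A_c(m,\mu)=c^{-n-2}\sum_{a\in(\mathbb Z/c)^\times}\ \sum_{x\in(\mu+L)/cL}e\Big(\frac{a(Q(x)-m)}c\Big).$$

**Theorem 1.3.** *Suppose that $L$ is maximal, $n\ge3$ and $\Lambda=0$, and put $\delta=\frac{n-2}{n+6}$. For every $m\ge2$ in $Q(\mu)+\mathbb Z$,*
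$$I(m,\mu)+\tfrac12\mathsf{Gr}(m,\mu)=\frac{(2\pi)^\kappa m^{\kappa-1}}{\Gamma(\kappa)\sqrt D}\sum_{c\ge1}A_c(m,\mu)\Big(\log\frac{2\pi\sqrt m}c+h(P)+\frac{\gamma-\psi(\kappa)}2\Big)+O(m^{\kappa-1-\delta}\log m).$$
*Furthermore, $\sum_{0<m\le X}\mathsf{Gr}(m,\mu)\ll X^{\kappa-1}\log^2X$.*

In particular, the right hand side is always an upper bound for $I(m,\mu)$. The Green function exceeds $\eta m^{\kappa-1}$ for only $O(\eta^{-1}\log^2X)$ values of $m$ in $[X,2X]$.

**Corollary 1.4.** *In the setting of Theorem 1.3, fix $\eta>0$ and a finite set $S$ of primes of $K$. Consider the positive integers $m\le X$ with $\sum_cA_c(m,0)\ge\eta$. All but $O(\log^2X)$ of them are norms of special endomorphisms of some reduction of $A_P$. All but $O(X/\log X)$ of them occur at a prime outside $S$.*

The infinitude of primes with new special endomorphisms is due to Charles [Ch] for pairs of elliptic curves, and to [ST, SSTT] in higher dimension. Tayou [Ta] removed the hypothesis of good reduction. These proofs compare orders of magnitude along suitable sets of $m$, and the height of the point lies within their error terms. We take from [Ch, SSTT] the idea of combining a global height bound with the geometry of numbers to control near-special vectors, which underlies Lemma 4.2.

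For modular curves, related exact formulas for heights of Hecke orbits are due to Autissier [Au]. The differentiated singular series also appears in the integrals of Green functions computed in [Ku2, BK]. To our knowledge, the formulas above with their secondary terms are new.

Our results fall short of a complete theory in three respects.

- We assume potentially good reduction everywhere.
- We cannot show that $\mathsf{Gr}(m,\mu)$ is negligible for *every* $m$. This would need a lower bound for periods better than the Liouville inequality of §3.2.
- We say nothing about general abelian varieties, for which there are no special divisors.

Throughout, implied constants may depend on $P$, $\epsilon$, $\eta$ and $S$.

## 2. Special divisors and the product formula

### 2.1. Theta functions and Green functions

Let $(L,Q)$ be a maximal even lattice of signature $(N,2)$ with $N\ge1$. Write $(x,x)=2Q(x)$ and $k=N/2+1$. A point of the symmetric domain is an isotropic line $\mathbb Cz\subset L_{\mathbb C}$ with $(z,\bar z)<0$. It decomposes each $x\in L_{\mathbb R}$ as $x_++x_-$, with $x_-$ in the associated negative plane. Put
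$$R(x)=R(x,z)=-(x_-,x_-)=\frac{2|(x,z)|^2}{|(z,\bar z)|},\qquad |x|^2=2Q(x)+2R(x).$$
Then $|\cdot|$ is a Euclidean norm and $|x_-|^2=R(x)$. Kudla's Green functions [Ku1] are built from
$$\beta(r)=\int_1^\infty e^{-rt}\frac{dt}t,$$
which is positive and satisfies $\beta(r)=-\log r-\gamma+o(1)$ as $r\to0$.

Let $\tau=u+iv$ and $q=e(\tau)$, and let $(\mathfrak e_\mu)$ be the standard basis of $\mathbb C[L^\vee/L]$. The Siegel theta function
$$\Theta(\tau,z)=v\sum_{x\in L^\vee}e^{-2\pi vR(x,z)}q^{Q(x)}\mathfrak e_x$$
transforms with weight $k-2$ under a Weil representation, which is unitary.

Let $M^!$ be the space of weakly holomorphic forms $f$ of weight $2-k$ for the dual representation, with coefficients $c_f(m,\mu)$. Let $\mathcal F_1$ be the part of the standard fundamental domain where $v\le1$. Integrating term by term over $v\ge1$ shows that Borcherds' regularized lift [Bo1] is
$$\Phi(f,z)=\int_{\mathcal F_1}f(\tau)\,\Theta(\tau,z)\frac{du\,dv}{v^2}+\sum_{\substack{x\in L^\vee\\R(x,z)\ne0}}c_f(-Q(x),x)\,\beta(2\pi R(x,z)).\tag{2.1}$$
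We use (2.1) at every $z$, including points of the special divisors.

### 2.2. Integral models

We recall the facts we need; see [AGHM2, §4] and [HM, §6] for (a) and (b).

**(a)** The GSpin Shimura variety of $L$ has a normal flat model $\mathcal M$ over $\mathbb Z$, which is smooth if $L$ is unimodular. It carries a Kuga–Satake abelian scheme $A$ and a line bundle $\omega$. A complex point determines a lattice in the genus of $L$ and a line $\mathbb Cz$, which is the fibre of $\omega$. Over each $\mathbb Z_{(p)}$ the model is finite over a Siegel moduli stack. Hence an algebraic point whose Kuga–Satake variety has potentially good reduction everywhere is integral over some number field.

**(b)** For a connected scheme $S\to\mathcal M$, the special endomorphisms form a positive definite even lattice $V(S)$ of rank at most $N+2$. There are subsets $V_\mu(S)\subset V(S)_{\mathbb Q}$ for $\mu\in L^\vee/L$, with $V_0=V$. At a complex point, these consist of the vectors of the coset $\mu$ orthogonal to $z$. For $m>0$, the stack $\mathcal Z(m,\mu)$ of elements $x\in V_\mu$ with $Q(x)=m$ is finite and unramified over $\mathcal M$. Étale locally, its branch through $x$ is a Cartier divisor $g_x=0$.

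**(c)** If $L$ is unimodular, the conormal bundle of $\mathcal Z(m,0)\to\mathcal M$ is canonically isomorphic to $\omega$. Over $\mathbb C$, a section $z$ of $\omega$ corresponds to the class of the function $(x,z)$. The isomorphism is given by the obstruction to deforming $x$; see [AGHM1, §5] and [HM, §6].

**(d)** ([HM, Theorem A]) Let $f\in M^!$ have integral coefficients. After replacing $f$ by a positive multiple, there is a rational section $\Psi(f)$ of $\omega^{c_f(0,0)}$ on $\mathcal M$ with
$$\mathrm{div}\,\Psi(f)=\sum_{m>0,\ \mu}c_f(-m,\mu)\,\mathcal Z(m,\mu),\qquad -\log\|\Psi(f)\|^2=\Phi(f,\cdot).$$
The second identity holds away from the special divisors involved, for the metric $\|z\|^2=|(z,\bar z)|/4\pi e^\gamma$.

Fix $P\in\mathcal M(O_K)$. Let $h(P)$ be the arithmetic degree of $P^*\omega$ for the metric $|(z,\bar z)|$, divided by $[K:\mathbb Q]$. The same normalized degree for the metric in (d) is $H/2$, where
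$$H=2h(P)+\log4\pi+\gamma.$$

**Remark 2.1.** Suppose $L$ is unimodular, and let $g=\dim A$. A local generator $z$ of $\omega$ maps $H^1_{\mathrm{dR}}(A)/\mathrm{Fil}^1$ isomorphically onto $\mathrm{Fil}^1$. Taking determinants gives $\omega^{g}\cong(\det\mathrm{Fil}^1)^2$, and the Clifford relation $z\bar z+\bar zz=(z,\bar z)$ shows that this is an isometry. Thus $h(P)=2h(A_P)/g$. ⋄

### 2.3. The product formula

Put $\Lambda=V(P_{\overline K})$, and enlarge $K$ so that $\Lambda=V(P)$. **From now on we assume that $L$ is unimodular or that $\Lambda=0$.**

Each embedding $\sigma:K\to\mathbb C$ gives a pair $(L_\sigma,z_\sigma)$ with $L_\sigma^\vee\cap z_\sigma^\perp=\Lambda$. We write $\mathrm{Av}$ for the average over $\sigma$, and usually drop $\sigma$ from the notation. Define
$$I(m,\mu)=\sum_{\mathfrak p,j}{}^{*}\#\{x\in V_\mu(P_{\breve O_{\mathfrak p}/\mathfrak p^j})\setminus\Lambda:\ Q(x)=m\},\qquad
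\mathsf{Gr}(m,\mu)=\mathrm{Av}\sum_{\substack{x\in(\mu+L)\setminus\Lambda\\Q(x)=m}}\beta(2\pi R(x)).$$
The first sum is finite. Indeed, $P^*\mathcal Z(m,\mu)$ is finite and unramified over $O_K$, and its generic fibre consists of vectors of $\Lambda$.

**Proposition 2.2.** *For every $f\in M^!$,*
$$H\sum_{x\in\Lambda}c_f(-Q(x),0)=2\sum_{m>0,\ \mu}c_f(-m,\mu)\,I(m,\mu)+\mathrm{Av}\,\Phi(f,z).$$

*Proof.* The space $M^!$ is spanned by forms with integral coefficients [Mc], so we may assume that (d) applies to $f$. Put $\nu=\sum_{x\in\Lambda}c_f(-Q(x),0)$.

Let $s$ be the geometric point of $P$ above $\mathfrak p$. By normality, in an étale neighbourhood of $s$ the section $\Psi(f)$ is a generator of $\omega^{c_f(0,0)}$ multiplied by
$$\prod_\mu\prod_{0\ne x\in V_\mu(s)}g_x^{\,c_f(-Q(x),\mu)}.$$
Pull back to $P$ the generator and the factors with $x\notin\Lambda$. Replace each $g_x$ with $x\in\Lambda$ by its conormal class, which generates $P^*\omega$ by (c).

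The result does not depend on the choice of local equations. It can therefore be formed in the generic fibre, and is a non-zero element $\Psi^\flat\in(P^*\omega)^\nu\otimes K$ independent of $\mathfrak p$.

For $x\notin\Lambda$, the valuation of $g_x(P)$ is the number of $j\ge1$ such that $x$ lifts modulo $\mathfrak p^j$. So the finite places contribute $\sum c_f(-m,\mu)I(m,\mu)$ to the normalized degree of $\Psi^\flat$.

At a complex place, the section $z\mapsto(x,z)$ of $\omega^{-1}$ has squared norm $2\pi e^\gamma R(x,z)$. Hence
$$-\log\|\Psi^\flat\|_\sigma^2=\lim_{z\to z_\sigma}\Big(\Phi(f,z)+\sum_{0\ne x\in\Lambda}c_f(-Q(x),0)\log\big(2\pi e^\gamma R(x,z)\big)\Big)=\Phi(f,z_\sigma),$$
by (2.1) and the expansion of $\beta$. The total normalized degree is $\nu H/2$, which gives the formula. ∎

## 3. The arithmetic theta function of a point

### 3.1. Modularity

Let $\theta_\Lambda=\sum_{x\in\Lambda}q^{Q(x)}\mathfrak e_0$, and consider the formal series
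$$\theta_P(\tau)=-(H+\log v)\,\theta_\Lambda(\tau)+2\sum_{m>0,\ \mu}I(m,\mu)\,q^m\mathfrak e_\mu+\mathrm{Av}\sum_{x\in L^\vee\setminus\Lambda}\beta(2\pi vR(x))\,q^{Q(x)}\mathfrak e_x.$$
This is twice the normalized degree along $P$ of Kudla's arithmetic theta function. The modularity of the latter follows from [HM] and [ES], as noted in [BZ, §6]. We give the argument because we need low weights and improper intersections.

**Theorem 3.1.** *The series $\theta_P$ converges absolutely to a smooth function that transforms with weight $k$. There is a constant $c_0>0$ such that*
$$\theta_P(\tau)=-(H+\log v)\,\mathfrak e_0+O(e^{-c_0v})\qquad(v\ge\tfrac12).\tag{3.1}$$

*Proof.* Fix $z=z_\sigma$, and let $\mathbf L=-2iv^2\partial/\partial\bar\tau$ be the lowering operator. By [ES, §2.5 and §3.1], there is a smooth form $G$ of weight $k$, of at most exponential growth at $\infty$, with $\mathbf LG=-\Theta(\cdot,z)$. The formal series
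$$\Xi=-\log v\cdot\theta_\Lambda+\sum_{x\in L^\vee\setminus\Lambda}\beta(2\pi vR(x))\,q^{Q(x)}\mathfrak e_x$$
satisfies the same equation coefficientwise. So $B=G-\Xi$ is a formal $q$-series with constant coefficients.

The coefficients of $\Xi$ of negative index tend to $0$ as $v\to\infty$. By the growth condition, so do the coefficients of $G$ of sufficiently negative index. Thus $B$ is a Laurent series.

For $f\in M^!$, Stokes' theorem gives
$$-\int_{\mathcal F_1}f\,\Theta\,\frac{du\,dv}{v^2}=\int_0^1(fG)(u+i)\,du=\mathrm{CT}(fB)+\sum_{x\in L^\vee\setminus\Lambda}c_f(-Q(x),x)\,\beta(2\pi R(x)),$$
where $\mathrm{CT}$ denotes the constant term. By (2.1), this says that $\mathrm{CT}(fB)=-\Phi(f,z)$.

Now consider the Laurent series
$$C:=\theta_P-\mathrm{Av}\,G=-H\theta_\Lambda+2\sum I(m,\mu)\,q^m\mathfrak e_\mu-\mathrm{Av}\,B.$$
It is invariant under $\mu\mapsto-\mu$, and Proposition 2.2 shows that $\mathrm{CT}(fC)=0$ for all $f\in M^!$. Apply Borcherds' criterion [Bo2, Theorem 3.1] to $C$ times a large power of the discriminant cusp form. It shows that $C$ is a weakly holomorphic modular form of weight $k$.

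Hence $\theta_P$ is the Fourier series of a smooth modular form, and converges absolutely. Apart from the multiple of $\theta_\Lambda$, every term in its definition has a non-negative coefficient, so the series also converges absolutely term by term.

For $v\ge\frac12$, compare each term with its value at $v=\frac12$, using $\beta(2\pi vR)\le e^{-2\pi(v-1/2)R}\beta(\pi R)$. The numbers $Q(x)+R(x)=|x|^2/2$ for $x\neq 0$, and the indices $m>0$, are bounded away from zero. This gives (3.1). ∎

### 3.2. A Liouville inequality

Let $T=T_\sigma$ be the orthogonal complement of $\Lambda$ in $L_\sigma$. It has signature $(n,2)$, and $\kappa$ and $\alpha$ are as in the introduction. Put $b=1$ if $n\ge3$, and $b=2$ otherwise.

**Proposition 3.2.** *Suppose $\Lambda=0$. For every integer $m\ge1$,*
$$2I(m,0)+\mathrm{Av}\sum_{x\in L,\ Q(x)=m}\beta(2\pi R(x)/m)\ll m^\alpha\log^b(2m).$$

*Proof.* Here $k=\kappa$. The left hand side is a Fourier coefficient of $\theta_P$ at $v=1/m$, so it is $O\big(\int_0^1|\theta_P(u+i/m)|\,du\big)$.

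Let $Y(\tau)$ be the largest imaginary part in the $\mathrm{SL}_2(\mathbb Z)$-orbit of $\tau$. On the line $v=1/m$ we have $Y\le m$, and (3.1) gives
$$|\theta_P(\tau)|\ll m^{\kappa/2}\,Y(\tau)^{\kappa/2}\log(2m).$$

If $Y(\tau)>y\ge1$, then $u$ lies within $c^{-1}(my)^{-1/2}$ of a fraction with denominator $c\le(m/y)^{1/2}$. The set of such $u\in[0,1]$ has measure $O(1/y)$. Therefore
$$\int_0^1Y^{\kappa/2}du\ll1+\int_1^my^{\kappa/2-2}\,dy.$$
This is $O(m^{\kappa/2-1})$, $O(\log 2m)$ or $O(1)$ according as $\kappa>2$, $\kappa=2$ or $\kappa<2$. ∎

**Corollary 3.3.** *For any $\Lambda$, every non-zero $y\in T^\vee$ satisfies*
$$\log^+(1/R(y))\ll|y|^{2\alpha}\log^b(2+|y|).$$

*Proof.* Replacing $y$ by a fixed multiple, we may assume that $y\in T$. If $Q(y)\le0$, then $R(y)\ge|y|^2/2$ is bounded below. So assume $Q(y)>0$; in particular $n\ge1$.

Choose a maximal lattice $T'\supset T$ in $T_{\mathbb Q}$. The pair $(T',z)$ is a point of the Shimura variety of $T'$ with no special endomorphisms. After passing to a finite cover, this variety has a finite map to that of $L$, which sends the point to a Hecke translate of $\sigma(P)$. So the point is algebraic.

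Its Kuga–Satake variety is an isogeny factor of $A_P$, so the point is integral by (a). Apply Proposition 3.2 to it with $m=Q(y)\le|y|^2$, and keep only the term $x=y$. ∎

## 4. The limit formula

In §§4.1 and 4.2 the lattice $L$ is unimodular. Thus $\theta_P$ is scalar valued and $k\equiv2\bmod4$. Orthogonal projection identifies $L/\Lambda$ with $T^\vee$, and $|\Lambda^\vee/\Lambda|=D$.

### 4.1. Removing the Green functions

The finite and archimedean parts of $\theta_P$, taken modulo $\Lambda$, are
$$F(\tau)=\sum_{\mathfrak p,j}{}^{*}\sum_{\substack{y\in V_{\mathfrak p,j}/\Lambda\\Q(y)>0}}q^{Q(y)},\qquad
\mathcal A(\tau)=\mathrm{Av}\sum_{0\ne y\in T^\vee}\beta(2\pi vR(y))\,q^{Q(y)}.$$
Write $w=-i\tau=v-iu$. Powers and logarithms are taken with their principal branches.

**Theorem 4.1.** *Let $0<\epsilon<\frac14$. For large $X$, $v=1/X$ and $|u|\le X^{-1/2-\epsilon}$,*
$$F(\tau)=\frac{\sqrt D}2\,w^{-\kappa}\,(H-\log2w)+O(X^{\alpha+3\epsilon}).$$

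*Proof.* Put $Y=\mathrm{Im}(-1/\tau)=v/|w|^2$, so that $Y\ge X^{2\epsilon}/2$. Since $\tau^{-k}=-w^{-k}$, Theorem 3.1 gives
$$\theta_P(\tau)=w^{-k}\big(H+\log Y+O(e^{-c_0Y})\big).\tag{4.1}$$

Group the vectors occurring in $\theta_P$ into cosets of $\Lambda$. The coset with projection $y$ to $\Lambda^\perp$ contributes a multiple of $q^{Q(y)}\theta_{\Lambda+\lambda}(\tau)$, for some $\lambda\in\Lambda^\vee$. By Poisson summation, and after decreasing $c_0$,
$$\theta_{\Lambda+\lambda}(\tau)=D^{-1/2}w^{\kappa-k}\big(1+O(e^{-c_0Y})\big)$$
uniformly in $\lambda$.

First take $u=0$. Positivity shows that the non-zero torsion elements of the groups $V_{\mathfrak p,j}/\Lambda$ have finite total weight. Together with (4.1), it also gives
$$F(iv)+\mathcal A(iv)\ll X^\kappa\log X.\tag{4.2}$$
For general $u$, (4.2) shows that the relative errors $O(e^{-c_0Y})$ have a negligible sum. Hence
$$2F(\tau)+\mathcal A(\tau)=\sqrt D\,w^{-\kappa}\Big(H+\log\frac v{w\bar w}\Big)+O(\log X).\tag{4.3}$$

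We now evaluate $\mathcal A$. With $w_t=2tv-w=(2t-1)v+iu$, the definition of $\beta$ gives
$$\mathcal A(\tau)=\mathrm{Av}\int_1^\infty(\vartheta_t(\tau)-1)\frac{dt}t,\qquad
\vartheta_t(\tau)=\sum_{y\in T^\vee}e^{-\pi w|y_+|^2-\pi w_t|y_-|^2}.$$
By Poisson summation,
$$\vartheta_t(\tau)=\sqrt D\,w^{-n/2}w_t^{-1}\sum_{\xi\in T}e^{-\pi|\xi_+|^2/w-\pi|\xi_-|^2/w_t}.$$
Put $t_0=X^{1-2\epsilon}$. For $1\le t\le t_0$, both $\mathrm{Re}(1/w)$ and $\mathrm{Re}(1/w_t)$ are at least $X^{2\epsilon}/4$. The terms with $\xi\ne0$ then contribute less than any power of $1/X$.

For $t\ge t_0$ we use $|\vartheta_t(\tau)-1|\le\vartheta_t(iv)-1$, and note that the right hand side decreases with $t$. The range $t_0\le t\le X$ contributes at most
$$\vartheta_{t_0}(iv)\log X\ll X^{n/2+2\epsilon}\log X.$$
The range $t\ge X$ contributes at most $\sum_{y\ne0}\beta(2\pi R(y))e^{-2\pi Q(y)/X}$. This is $O(X^{\alpha+\epsilon})$ by Lemma 4.2 below.

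The integral of the term $\xi=0$ over $t\ge t_0$ is $O(X^{n/2+2\epsilon})$, and $n/2\le\alpha$. Finally, since $w_1=\bar w$,
$$\int_1^\infty\frac{dt}{t\,w_t}=\frac1w\log\frac{2v}{\bar w}.\tag{4.4}$$
Therefore
$$\mathcal A(\tau)=\sqrt D\,w^{-\kappa}\log\frac{2v}{\bar w}+O(X^{\alpha+3\epsilon}).$$
Subtract this from (4.3). The terms in $v$ and $\bar w$ cancel, and the theorem follows. ∎

We still owe the following estimate. It also holds when $L$ is maximal and $\Lambda=0$.

**Lemma 4.2.** *For $X\ge2$,*
$$\sum_{0\ne y\in T^\vee}\beta(2\pi R(y))\,e^{-2\pi Q(y)/X}\ll X^{\alpha+\epsilon}.$$
*If $n\ge3$, the sum is $O(X^{n/2}\log^2X)$.*

*Proof.* Since $\beta(2r)e^r\le\beta(r)$, each term is at most $\beta(\pi R(y))e^{-\pi|y|^2/X}$. By partial summation, it suffices to prove the same bounds for
$$\sum_{0<|y|^2\le X}\beta(\pi R(y))\ \ll\ \sum_{|y|^2\le X}e^{-R(y)}+\int_0^\infty \mathsf n(U)\,dU,$$
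where $\mathsf n(U)$ counts the non-zero $y\in T^\vee$ with $|y|^2\le X$ and $R(y)\le e^{-U}$.

A box of side $1$ contains $O(1)$ lattice points. So the first sum on the right, and each $\mathsf n(U)$, are $O(X^{n/2})$. If $n=0$, then $\mathsf n(U)=0$ for large $U$ and we are done.

Let $U$ exceed a large constant $U_0$. Consider the vectors counted by $\mathsf n(U)$, together with $0$. The difference of any two of them has $R\le4e^{-U}$. By Corollary 3.3, it has length at least
$$a(U)=c_1\,(U/\log^bU)^{1/2\alpha}$$
for some $c_1>0$.

The components $y_+$ of these vectors are therefore $a(U)/2$-separated, and they lie in a ball of radius $\sqrt X$ in $\mathbb R^n$. If $\mathsf n(U)\ne0$, it follows that $a(U)\le\sqrt X$ and $\mathsf n(U)\ll(\sqrt X/a(U))^n$. Thus
$$\int_{U_0}^\infty \mathsf n(U)\,dU\ll X^{n/2}\int_{U_0}^{O(X^\alpha\log^bX)}\Big(\frac{\log^bU}U\Big)^{n/2\alpha}dU.$$
Since $n\le2\alpha$, this is $O(X^{\alpha+\epsilon})$. If $n\ge3$, then $n=2\alpha$ and $b=1$, and it is $O(X^{n/2}\log^2X)$. ∎

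### 4.2. Proof of Theorem 1.2

The exponents of $F$ lie in $\frac1{2D}\mathbb Z_{>0}$, so $F(iv)$ decays exponentially as $v\to\infty$. By positivity and (4.2), for $\mathrm{Re}\,s>\kappa$ we have
$$(2\pi)^{-s}\Gamma(s)\,\zeta_P(s)=\int_0^\infty F(iv)\,v^{s-1}\,dv.$$
By Theorem 4.1 with $u=0$, the integral differs from
$$\frac{\sqrt D}2\left(\frac1{(s-\kappa)^2}+\frac{H-\log2}{s-\kappa}\right)$$
by a function holomorphic for $\mathrm{Re}\,s>\alpha$. Expanding $(2\pi)^s/\Gamma(s)$ at $s=\kappa$ gives the assertions about $\zeta_P$.

For the counting function, start from
$$w^{-s}=\frac{(2\pi)^s}{\Gamma(s)}\int_0^\infty t^{s-1}e^{-2\pi tw}\,dt$$
and its derivative in $s$. These show that the main term $F_0(\tau)$ of Theorem 4.1 equals $\int_0^\infty\rho(t)\,e(t\tau)\,dt$, where
$$\rho(t)=\frac{(2\pi)^\kappa\sqrt D}{\Gamma(\kappa)}\,t^{\kappa-1}\Big(\log(2\pi\sqrt t)+h(P)+\frac{\gamma-\psi(\kappa)}2\Big).$$
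The claimed main term for $\mathcal N_P(X)$ is $\int_0^X\rho(t)\,dt$.

Put $\Delta=X^{-1/2+2\epsilon}$. Choose a smooth function $\varphi:\mathbb R\to[0,1]$, supported in $[-1,1+\Delta]$ and equal to $1$ on $[0,1-\Delta]$, with $\varphi^{(i)}\ll\Delta^{-i}$ and $\int|\varphi^{(i)}|\ll\Delta^{1-i}$ for $i\geq 1$. By Fourier inversion,
$$\varphi(t/X)=\int_{\mathbb R}g(u)\,e\big(t(u+i/X)\big)\,du,\qquad g(u)\ll_J\frac X{1+X|u|}\,(1+\Delta X|u|)^{-J}$$
for every $J$. Hence
$$\sum_{\mathfrak p,j}{}^{*}\sum_{Q(y)>0}\varphi\Big(\frac{Q(y)}X\Big)-\int_0^\infty\varphi\Big(\frac tX\Big)\rho(t)\,dt=\int_{\mathbb R}g(u)\,(F-F_0)(u+i/X)\,du.$$

On this line both $F$ and $F_0$ are $O(X^\kappa\log X)$, so the range $|u|\ge X^{-1/2-\epsilon}$ is negligible. By Theorem 4.1, the remaining range contributes $O(X^{\alpha+3\epsilon}\log X)$.

We may choose $\varphi$ to lie either above or below the indicator function of $[0,1]$ on $[0,\infty)$. In both cases $\int\varphi(t/X)\rho(t)\,dt$ differs from $\int_0^X\rho$ by $O(\Delta X^\kappa\log X)$. As $\alpha\le\kappa-\frac12$ and $\epsilon$ is arbitrary, the theorem follows. ∎

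### 4.3. Elliptic curves

*Proof of Theorem 1.1.* Take $L=(M_2(\mathbb Z),\det)$. Then $\mathcal M$ is the moduli stack of pairs $(E,E')$, and $V=\mathrm{Hom}(E,E')$ with $Q=\deg$. Moreover $\omega=\omega_E\otimes\omega_{E'}$ and $h(P)=h(E)+h(E')$.

In case (ii) we have $\Lambda=0$, $\kappa=2$ and $D=1$. Apply Theorem 1.2, using $\psi(3)=\frac32-\gamma$.

In case (i), take $P=(E,E)$. Then $\Lambda=\mathbb Z$, $\kappa=\frac32$ and $D=2$, and the form on $\mathrm{End}/\mathbb Z$ is $|\mathrm{disc}|/4$. Apply Theorem 1.2 at $X/4$, using $\psi(\frac52)=\frac83-\gamma-2\log2$. ∎

**Remark 4.3.** We explain the relation to the Chowla–Selberg formula, which also gives a check on the constants. Suppose $E$ has complex multiplication by the maximal order of a field $\mathbf k$ of class number one and odd discriminant $-D$. Let $\chi$ be the quadratic character of $\mathbf k$, and let $P=(E,E)$, so that $\kappa=1$. Gross's description of the rings $\mathrm{End}(E_{\mathfrak p,j})$ [Gr] gives
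$$\zeta_P(s)=\frac{|O_{\mathbf k}^\times|}2\,D^s\,\zeta_{\mathbf k}(s)\Big(\frac{L'}L(s,\chi)-\frac{\zeta'}\zeta(s)\Big).$$
Comparing Laurent expansions at $s=1$ with Theorem 1.2, we obtain
$$2h(E)=\frac{L'}L(1,\chi)+\frac12\log D-\log2\pi-\gamma,$$
which is the Chowla–Selberg formula. ⋄

## 5. Individual special divisors

In this section $L$ is maximal of signature $(n,2)$ with $n\ge3$, and $\Lambda=0$. Thus $T=L$ and $k=\kappa>2$. We repeat the computation of §4.1 near every rational point.

### 5.1. Proof of Theorem 1.3

The bound for $\sum_{m\le X}\mathsf{Gr}(m,\mu)$ is immediate from Lemma 4.2.

Put $v=1/m$ and $t_0=m^\delta$, and now let
$$\vartheta_t(\tau)=\mathrm{Av}\sum_{x\in\mu+L}e^{-2\pi vtR(x)}q^{Q(x)}.$$
Write $\theta_{P,\mu}$ for the $\mu$-component of $\theta_P$. Then
$$2I(m,\mu)+\mathrm{Av}\sum_{\substack{x\in\mu+L\\Q(x)=m}}\beta\Big(\frac{2\pi t_0R(x)}m\Big)=\int_0^1\Big(\theta_{P,\mu}(\tau)-\int_1^{t_0}\vartheta_t(\tau)\frac{dt}t\Big)e(-m\tau)\,d(\mathrm{Re}\,\tau).\tag{5.1}$$

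We use the Farey dissection of order $\lfloor\sqrt m\rfloor$. On the arc around $a/c$, write
$$\tau=\frac ac+u+iv,\qquad w=v-iu,\qquad w_t=2tv-w,\qquad Y=\frac v{c^2|w|^2}.$$
The arc is contained in $|u|\le1/(c\sqrt m)$ and contains $|u|\le1/(2c\sqrt m)$. In particular $Y\ge\frac12$. Note also that $(c|w|)^{-2}=mY$.

For $\xi\in L^\vee$, put
$$G(\xi)=\frac1{c^{n+2}\sqrt D}\sum_{x\in(\mu+L)/cL}e\Big(\frac{aQ(x)+(x,\xi)}c\Big).$$
Squaring the sum gives the usual bound $G(\xi)\ll c^{-k}$. The number $G(0)$ does not depend on the embedding $\sigma$. By Poisson summation,
$$\vartheta_t(\tau)=w^{-n/2}w_t^{-1}\,\mathrm{Av}\sum_{\xi\in L^\vee}G(\xi)\exp\Big(-\frac\pi{c^2}\Big(\frac{|\xi_+|^2}w+\frac{|\xi_-|^2}{w_t}\Big)\Big).\tag{5.2}$$

Let $\lambda=2t-1$. Then $|w_t|\ge|w|$ and $\mathrm{Re}(1/w_t)\ge\lambda^{-1}\mathrm{Re}(1/w)$. The terms with $\xi\ne0$ are therefore bounded by a constant times
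$$(mY)^{k/2}\sum_{\xi\ne0}e^{-\pi Y(|\xi_+|^2+|\xi_-|^2/\lambda)}.$$
The last sum is $O(\lambda/Y)$ if $Y\le\lambda$, and decays exponentially in $Y/\lambda$ if $Y\ge\lambda$. Since $k\ge2$, we obtain
$$\vartheta_t(\tau)=G(0)\,w^{-n/2}w_t^{-1}+O\big((mt)^{k/2}\big).\tag{5.3}$$

Next, let $g$ be an element of the metaplectic modular group sending $a/c$ to $\infty$, so that $\mathrm{Im}(g\tau)=Y$. The function $v\vartheta_1$ is a component of $\mathrm{Av}\,\Theta$, which has weight $k-2$. Its leading term as $Y\to\infty$ is thus the $\mu$-component of $Y\cdot(\mathfrak e_0|_{k-2}\,g)$.

Comparing with (5.2), we see that $\mathfrak e_0|_{k-2}\,g$ has $\mu$-component $G(0)c^2w^{2-k}$. Since $(c\tau-a)^2=-c^2w^2$, the $\mu$-component of $\mathfrak e_0|_k\,g$ is $-G(0)w^{-k}$. Theorem 3.1 now gives
$$\theta_{P,\mu}(\tau)=G(0)\,w^{-k}(H+\log Y)+O(m^{k/2}).\tag{5.4}$$

By (5.3), (5.4) and (4.4), the bracket in (5.1) equals
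$$G(0)\,w^{-k}\big(H-\log(2c^2w)\big)+O\Big(c^{-k}|w|^{-n/2}\frac m{t_0}\Big)+O\big((mt_0)^{k/2}\big).$$
As $n\ge3$, we have $\int_{\mathbb R}|w|^{-n/2}du\ll m^{n/2-1}$ and $\sum_cc^{1-k}<\infty$. So the two error terms contribute
$$O\big(m^{k-1}/t_0+(mt_0)^{k/2}\big)=O(m^{k-1-\delta})\tag{5.5}$$
to (5.1).

In the main term, extend each arc to $u\in\mathbb R$, and then extend the sum to all $c\ge1$. The cost is at most a constant times
$$\log m\sum_{c\le\sqrt m}c^{1-k}(c\sqrt m)^{k-1}+m^{k-1}\sum_{c>\sqrt m}c^{1-k}\log c\ \ll\ m^{k/2}\log m.$$
Now $e(-m\tau)=e(-am/c)\,e^{2\pi mw}$, and
$$\int_{\mathbb R}w^{-s}e^{2\pi mw}\,du=\frac{(2\pi)^sm^{s-1}}{\Gamma(s)}.$$
Using this identity and its derivative at $s=k$, the completed main term is
$$\frac{(2\pi)^km^{k-1}}{\Gamma(k)\sqrt D}\sum_{c\ge1}A_c(m,\mu)\big(H-\log(2c^2)+\log(2\pi m)-\psi(k)\big).$$
This is twice the main term in the theorem.

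Finally, we compare the Green function in (5.1) with $\mathsf{Gr}(m,\mu)$. Their difference is
$$\int_{t_0}^m\mathrm{Av}\sum_{\substack{x\in\mu+L\\Q(x)=m}}e^{-2\pi tR(x)/m}\,\frac{dt}t.$$
The inner sum decreases with $t$. At $t=t_0$ it is the $m$-th coefficient of $\vartheta_{t_0}$, which is bounded by (5.5), as one sees by integrating (5.3) over the arcs. The difference is therefore $O(m^{k-1-\delta}\log m)$. ∎

### 5.2. Proof of Corollary 1.4

Consider the integers $m\in[X,2X]$ with $\sum_cA_c(m,0)\ge\eta$, for large $X$. Since $A_c\ll c^{1-k}$, the sum $\sum_cA_c\log c$ is bounded. Theorem 1.3 thus gives
$$I(m,0)+\tfrac12\mathsf{Gr}(m,0)\gg X^{k-1}\log X.$$
By the bound for $\sum_m\mathsf{Gr}(m,0)$, all but $O(\log X)$ of these $m$ satisfy
$$I(m,0)\gg X^{k-1}\log X.\tag{5.6}$$
Summing over dyadic intervals proves the first assertion.

Now fix a prime $\mathfrak p$. When $V_{\mathfrak p,j}\neq0$, let $a_j$ be the minimum of $Q$ on its non-zero vectors. A minimal vector is counted at least $j$ times in $I(a_j,0)$, so Proposition 3.2 gives $j\ll a_j^{k-1}\log(2a_j)$. Hence $\sum_ja_j^{-k}<\infty$.

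The lattice $V_{\mathfrak p,j}$ has rank at most $2k$. By packing, it has $O((X/a_j)^k)$ non-zero vectors of norm at most $2X$. So the primes in $S$ contribute $O(X^k)$ to $\sum_{m\le2X}I(m,0)$.

It follows that they can account for all of $I(m,0)$ for only $O(X/\log X)$ of the integers satisfying (5.6). Summing over dyadic intervals proves the second assertion. ∎
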